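\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{\arabic{enumi}.)}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{On Moishezon manifolds with the Oka property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Complex Lie groups and their homogeneous spaces are the basic examples of \emph{elliptic} manifolds, i.e., of complex manifolds carrying a dominating holomorphic spray. In \emph{Oka's principle for holomorphic sections of elliptic bundles}, \cite{Gr}, Gromov showed that elliptic manifolds have what is now called the Oka property, and that the converse holds for Stein manifolds. Kusakabe found noncompact Oka manifolds which are not elliptic (\cite{Ku}).

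Two results are known in the compact case. In \emph{Every projective Oka manifold is elliptic}, \cite{FL}, Forstneri\v c and L\'arusson proved the statement of their title. In \emph{Atiyah classes and ellipticity of Oka manifolds}, \cite{KM}, Kusakabe and Matsumura extended it to weakly pseudoconvex manifolds with a positive line bundle, and they gave compact K\"ahler counterexamples of algebraic dimension zero. This leaves open what happens on compact manifolds which have as many meromorphic functions as a projective one, but no positive line bundle.

We settle this case:

\medskip
\noindent\textbf{Theorem~\ref{main}} \emph{For a compact Moishezon manifold $X$ the following conditions are equivalent:
\begin{enumerate}
\item $X$ is an Oka manifold,
\item $X$ is subelliptic,
\item $X$ is elliptic.
\end{enumerate}}

\noindent Recall that a compact connected complex manifold is \emph{Moishezon} if its algebraic dimension equals its dimension, or equivalently, if it has a big line bundle. Such a manifold need not be an algebraic variety. It may contain a curve on which every line bundle has degree zero, even if it is Oka (Example~\ref{hironaka}).

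In \cite{FL} and \cite{KM}, a spray is first constructed near the zero section of a negative vector bundle and then extended to the total space. We keep this division into a local and a global step. A nonprojective manifold has no negative vector bundle, however, so both steps need other tools. The local step is part of the following structure theorem, which does not involve the Oka property:

\medskip
\noindent\textbf{Theorem~\ref{structure}} \emph{Let $X$ be a compact Moishezon manifold, viewed as an algebraic space. There is a principal bundle $Q\to X$ under a connected linear algebraic group such that $Q$ is a quasi--affine variety. Furthermore:
\begin{enumerate}
\item Every coherent sheaf on $X$ is a quotient of a vector bundle.
\item Some vector bundle on $X$ carries a local dominating spray.
\end{enumerate}}

\noindent Recall that 1.) is called the \emph{resolution property}. It is classical for smooth varieties and holds on compact complex surfaces (\cite{Sch}), but it fails on some compact K\"ahler manifolds (\cite{Vo}). For its relation to quasi--affine principal bundles, and for the question whether separated algebraic spaces have it, see \cite{Th} and \cite{To}. We know of no published proof for Moishezon manifolds and include one, based on frame bundles of higher order.

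For the global step we replace the negative bundle by a singular family $Z$ of vector spaces over $X$ whose zero section can be contracted. The local spray is extended over $Z$, and 1.) provides a vector bundle to which it can be pulled back without losing domination.

Sections~\ref{sec jets} and~\ref{sec frames} contain the proof of Theorem~\ref{structure}. The space $Z$ is constructed in section~\ref{sec cones}, and Theorem~\ref{main} follows in section~\ref{sec oka}.

\section{Sprays and algebraic spaces}\label{sec prelim}

We collect the definitions and the known results that will be used.

\begin{para}\label{sprays}
\textbf{Sprays.} (\cite{Gr}, or \cite{Fo}, 5.6). A \emph{local spray} on a complex manifold $X$ consists of a holomorphic vector bundle $E\to X$ and a holomorphic map $s$ from a neighborhood of the zero section to $X$, such that $s(0_x)=x$ for all $x$. Its \emph{fiber derivative} is the bundle map
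\[E\longrightarrow T_X,\qquad v\longmapsto \frac{d}{d\tau}\Big|_{\tau=0}s(\tau v).\]
We call $s$ \emph{dominating} if this map is surjective, and a \emph{spray} if $s$ is defined on all of $E$. The manifold $X$ is \emph{elliptic} if it has a dominating spray. It is \emph{subelliptic} if it has finitely many sprays such that the images of their fiber derivatives together span every tangent space.
\end{para}

\begin{para}\label{okadef}
\textbf{The Oka property.} (\cite{Fo}, 5.4). $X$ is an \emph{Oka manifold} if every holomorphic map to $X$ from a neighborhood of a compact convex set $K\subset\C^n$ is a uniform limit on $K$ of holomorphic maps $\C^n\to X$. Subelliptic manifolds are Oka. The Oka property is preserved by products, and it passes up and down along unramified coverings and along holomorphic fiber bundles with Oka fiber (\cite{Fo}, 5.6). We need the following part of \cite{Fo}, Theorem~5.4.4:
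\end{para}

\begin{theorem}[Forstneri\v c]\label{oka}
Let $X$ be an Oka manifold, $\Sigma$ a reduced Stein space and $K\subset\Sigma$ a holomorphically convex compact set. A continuous map $\Sigma\to X$ which is holomorphic near $K$ is a uniform limit on $K$ of holomorphic maps $\Sigma\to X$.
\end{theorem}

\begin{para}\label{spaces}
\textbf{Algebraic spaces.} By Artin's theorem (\cite{Ar}, Theorem~7.3), a compact Moishezon manifold is the analytification of a smooth proper algebraic space over $\C$. We use three standard facts.
\begin{enumerate}
\item[(a)] In a separated algebraic space, every point of codimension $\le1$ lies in an open subscheme (\cite{St}, Tag 0ADD).
\item[(b)] In a smooth irreducible separated algebraic space, the complement of a nonempty affine open subscheme is a divisor. Indeed, the inclusion is an affine morphism, so an \'etale cover reduces this to the case of schemes.
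\item[(c)] An algebraic space which is separated and quasi--finite over a scheme is a scheme (\cite{Kn}, II.6.16).
\end{enumerate}
\end{para}

\begin{example}\label{hironaka}
Let $H$ be Hironaka's complete nonprojective threefold, built from two conics in $\PP^3$ that meet in two points (\cite{Ha}, Appendix~B, 3.4.1; \cite{Kn}, Introduction). For a symmetric choice of the conics, $H$ has an involution $\sigma$ and an irreducible curve $l$ such that $l+\sigma(l)$ is numerically trivial. Zariski locally, $H$ arises from open subsets of $\A^3$ by blowing up smooth curves. Hence it is covered by open subsets of $\A^3$ (\cite{Gr}, \cite{BB}), and a complete variety with this property is elliptic (\cite{AKZ}).

Let $C$ be an elliptic curve and let $X$ be the quotient of $C\times H$ by the free involution which translates $C$ by a point of order two and acts on $H$ by $\sigma$. Then $X$ is Moishezon, and it is Oka by \ref{okadef}. The image of $\{0\}\times l$ is a numerically trivial irreducible curve. By \ref{spaces}(b) it meets no affine open subscheme. So $X$ is not a scheme.
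\end{example}

\begin{para}\label{torus}
\textbf{Divisors and torus bundles.} Let $M$ be a smooth irreducible separated algebraic space and let $U_1,\dots,U_l$ be nonempty affine open subschemes. By \ref{spaces}(b), there are effective divisors $D_j$ with support $M\setminus U_j$. Let
\[M[D]\longrightarrow M\]
be the principal $(\C^*)^l$--bundle of simultaneous trivializations of the line bundles $\OO(D_j)$. The canonical section of $\OO(D_j)$ becomes a regular function $g_j$ on $M[D]$. The set $\{g_j\ne0\}$ is the preimage of $U_j$, hence it is affine. In particular, if the $U_j$ cover $M$, then $M[D]$ is quasi--affine.
\end{para}

\begin{para}
\textbf{Notation and conventions.} Algebraic spaces are of finite type over $\C$. In sections~\ref{sec jets} to~\ref{sec cones}, sheaves and bundles are algebraic, while sprays are holomorphic. For a function $g$ on $M$ we write $M_g=\{g\neq0\}$. The dual of a bundle or sheaf $S$ is $S^*$. The norm of a vector or a matrix is the maximum of the norms of its entries.
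\end{para}

\section{Jets of surfaces}\label{sec jets}

In this section $M$ is a smooth irreducible separated algebraic space of dimension $n\ge2$, and $f:M\to Y$ is a morphism to a closed subvariety $Y\subset\A^N$. We are given polynomials $g_1,\dots,g_l$, none of them identically zero on $Y$, such that
\begin{equation}\label{iso}
f:M_{g_j\circ f}\longrightarrow Y_{g_j}\quad\text{is an isomorphism for } j=1,\dots,l.
\end{equation}
Let $z_1,\dots,z_n$ be formal coordinates at a closed point $x\in M$, and regard $f$ as an element of $\C[[z]]^N$. Put $t=(t_1,t_2)$ and $\psi_0=(t_1,t_2,0,\dots,0)$. We call the coordinates \emph{transversal} if the series $g_j(f(\psi_0))$ generate an ideal of finite codimension in $\C[[t]]$.

The fiber of $f$ through $x$ may be large. The next lemma says that a finite jet of the surface $f(\psi_0)$ nevertheless singles out $x$, also among the limits of nearby points. Let $R=\C[[\varepsilon]]$.

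\begin{lemma}\label{lift}
Suppose that the coordinates at $x$ are transversal. Then there is an integer $k\geq 1$ with the following property. Let $c:\Spec R\to M$ be a morphism sending the generic point into $M_{g_1\circ f}$, and let $\Phi\in R[t]^N$ be such that
\begin{enumerate}
\item $\Phi$ defines a point of $Y$ with values in $R[t]/(t)^{k+1}$,
\item $\Phi\equiv f(\psi_0)$ modulo $(\varepsilon)+(t)^{k+1}$,
\item $\Phi(0)=f\circ c$.
\end{enumerate}
Then $c$ sends the closed point to $x$.
\end{lemma}

The proof is a Newton iteration of the kind used in approximation theorems, for example in \cite{El}. Here each step is carried out on a smaller polydisc than the one before.

\begin{proof}
Let $F=(F_1,\dots,F_r)$ generate the ideal of $Y$, and denote Jacobian matrices by a prime. By \eqref{iso}, the complex
\[0\longrightarrow\C[[z]]^n\xrightarrow{\ f'\ }\C[[z]]^N\xrightarrow{F'(f)}\C[[z]]^r\]
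becomes exact after inverting $g_j(f)$, and the images of both maps become direct summands. Clearing denominators, we find $e\ge1$ and matrices $P_j,Q_j$ over $\C[[z]]$ with
\begin{equation}\label{homotopy}
P_jf'=g_j(f)^e\cdot\mathrm{id},\qquad f'P_j+Q_jF'(f)=g_j(f)^e\cdot\mathrm{id}.
\end{equation}
Choose $d\ge1$ such that the ideal generated by the $g_j(f(\psi_0))^e$ has codimension $\le d$ in $\C[[t]]$. We show that $k=8d$ has the required property.

This ideal contains $(t)^d$. By 2.) and Nakayama's lemma, it is the reduction modulo $\varepsilon$ of the ideal $J=(g_1(\Phi)^e,\dots,g_l(\Phi)^e)\subset R[[t]]$. Hence $R[[t]]/J$ is generated by $d$ elements as an $R$--module. By Cayley--Hamilton there are monic polynomials $h_1\in R[t_1]$ and $h_2\in R[t_2]$ of degree $d$ with
\[h_i=\sum\nolimits_j b_{ij}\,g_j(\Phi)^e,\qquad b_{ij}\in R[[t]].\]

Let $\mathbb K$ be the completed algebraic closure of $\C((\varepsilon))$. For $\rho\in|\mathbb K^*|$ with $\rho<1$, let $T_\rho$ be the Tate algebra of the polydisc of radius $\rho$ in the variables $t$. It carries the multiplicative norm $\|\sum a_It^I\|_\rho=\max|a_I|\rho^{|I|}$. Elements of $R[[t]]$ have norm $\le1$, and $\|h_i\|_\rho\ge\rho^d$. A series in $\C[[z]]$ can be evaluated at any $\psi\in T_\rho^n$ of norm $<1$, and the value has norm $\le1$.

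\medskip
\noindent\textbf{Claim:} \emph{Let $\psi\in T_\rho^n$ satisfy $\|\psi\|_\rho<1$ and $\|\Phi-f(\psi)\|_\rho\le\rho^{4d}$. Then there is $v\in T^n_\rho$ with $\|v\|_\rho\le\rho^{3d}$ and $\|\Phi-f(\psi+v)\|_\rho\le\rho^{6d}$.}

\medskip
\noindent\emph{Proof of the Claim.} We drop the index $\rho$, evaluate all matrices at $\psi$, and put $u=\Phi-f(\psi)$. We have $F(f(\psi))=0$, and $\|F(\Phi)\|\le\rho^{8d}$ by 1.). Taylor's formula gives $\|F'(f)u\|\le\rho^{8d}$. Define
\[\gamma_i=\sum\nolimits_jb_{ij}\,g_j(f(\psi))^e,\qquad P^{(i)}=\sum\nolimits_jb_{ij}P_j,\qquad v_i=P^{(i)}u.\]
Then $\|\gamma_i-h_i\|\le\rho^{4d}$ and $\|v_i\|\le\rho^{4d}$. The second identity in \eqref{homotopy} implies
\begin{equation}\label{almost}
\|f'v_1-h_1u\|\le\rho^{8d}.
\end{equation}
By the first identity, $P^{(2)}(f'v_1-h_1u)=\gamma_2v_1-h_1v_2$. Therefore
\begin{equation}\label{koszul}
\|h_2v_1-h_1v_2\|\le\rho^{8d}.
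\end{equation}

As a nonzero polynomial in $t_1$ alone, $h_1$ is $t_1$--distinguished in $T_\rho$. Weierstrass division (\cite{BGR}, 5.2.1) gives
\[v_1=h_1v+w,\qquad \|v_1\|=\max(\|h_1v\|,\|w\|).\]
In particular $\|v\|\le\rho^{3d}$. Taking the remainder does not increase norms, and it commutes with multiplication by polynomials in $t_2$. So the remainder of $h_2v_1-h_1v_2$ is $h_2w$, and \eqref{koszul} yields $\|w\|\le\rho^{7d}$. From \eqref{almost} and
\[h_1(f'v-u)=(f'v_1-h_1u)-f'w\]
we get $\|f'v-u\|\le\rho^{6d}$. Finally $\|f(\psi+v)-f(\psi)-f'v\|\le\|v\|^2\le\rho^{6d}$. This proves the Claim.

\medskip
Put $\rho_0=|\varepsilon|^{1/(4d)}$ and $\rho_{\nu+1}=\rho_\nu^{3/2}$. By 2.), the Claim applies to $\psi_0$ and $\rho_0$. Norms do not increase when the radius is decreased, and $\rho_\nu^{6d}=\rho_{\nu+1}^{4d}$. By induction we obtain $\psi_\nu\in T_{\rho_\nu}^n$ of norm $<1$ with
\[\|\Phi-f(\psi_\nu)\|_{\rho_\nu}\le\rho_\nu^{4d},\qquad|\psi_{\nu+1}(0)-\psi_\nu(0)|\le\rho_\nu^{3d}.\]
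The points $\psi_\nu(0)$ converge to some $a\in\mathbb K^n$ with $|a|<1$ and $f(a)=\Phi(0)$.

Let $\mathbb K^\circ$ be the valuation ring of $\mathbb K$. Evaluation at $a$ defines a morphism $c':\Spec\mathbb K^\circ\to\Spec\C[[z]]\to M$ which sends the closed point to $x$. By 3.), we have $f\circ c'=f\circ c$ on $\Spec\mathbb K^\circ$. Since $g_1(\Phi(0))\ne0$, \eqref{iso} shows that $c$ and $c'$ agree on $\Spec\mathbb K$. As $M$ is separated, they agree on $\Spec\mathbb K^\circ$.
\end{proof}

\section{Frame bundles}\label{sec frames}

Let $M$ be a smooth algebraic space of dimension $n$. The $k$--jets of formal coordinate systems at the points of $M$ form the \emph{frame bundle} $p:\mathrm{Fr}_k(M)\to M$. It is a principal bundle under the connected linear algebraic group
\[G_k=\operatorname{Aut}\big(\C[t_1,\dots,t_n]/(t_1,\dots,t_n)^{k+1}\big).\]
The morphisms $p$ and $\mathrm{Fr}_{k+1}(M)\to\mathrm{Fr}_k(M)$ are affine.

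\begin{theorem}\label{structure}
Let $X$ be a compact Moishezon manifold, viewed as an algebraic space. There is a principal bundle $Q\to X$ under a connected linear algebraic group such that $Q$ is a quasi--affine variety. Furthermore:
\begin{enumerate}
\item Every coherent sheaf on $X$ is a quotient of a vector bundle.
\item Some vector bundle on $X$ carries a local dominating spray.
\end{enumerate}
\end{theorem}

\begin{proof}
By \ref{spaces}(a) we can choose nonempty affine open subschemes $U_1,\dots,U_l$ of $X$, with $l\ge2$, whose union has a complement of codimension $\ge2$. Let $M=X[D]$ and $g_1,\dots,g_l$ be as in \ref{torus}. The rings $\OO(M_{g_j})=\OO(M)_{g_j}$ are finitely generated. Hence there is a finitely generated subalgebra $A\subset\OO(M)$ which contains the $g_j$ and satisfies $A_{g_j}=\OO(M_{g_j})$ for all $j$. The morphism $f:M\to Y=\Spec A$ satisfies \eqref{iso}, and the common zero set of the $g_j$ has codimension $\ge2$ in $M$.

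By Proposition~\ref{scheme} below, $P=\mathrm{Fr}_k(M)$ is a scheme for some $k$. It is smooth, irreducible and separated. The action of $(\C^*)^l$ on $M$ lifts to $P$ and commutes with $G_k$, so that $P\to X$ is a principal bundle under $G'=G_k\times(\C^*)^l$.

Cover $P$ by affine open sets $U'_1,\dots,U'_m$ with complementary divisors $D'_j$. On a normal variety with an action of a connected linear algebraic group, every line bundle has a linearizable power (\cite{KKLV}, Proposition~2.4). After multiplying the $D'_j$ by a positive integer, we may therefore lift the action of $G'$ to the bundles $\OO(D'_j)$. Then $Q=P[D']$ is quasi--affine by \ref{torus}, and $\pi:Q\to X$ is a principal bundle under $G=G'\times(\C^*)^m$.

Statement 1.) now follows as in \cite{Th}. If $S$ is coherent on $X$, then $\pi^*S$ is globally generated, and $H^0(Q,\pi^*S)$ is a union of finite dimensional $G$--modules. One of them, say $V$, generates $\pi^*S$. The equivariant surjection $V\otimes\OO_Q\to\pi^*S$ descends to $X$.

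For 2.), choose in the same way a finite dimensional $G$--module $V\subset H^0(Q,T_Q)$ which generates $T_Q$. Let $\Omega\subset Q\times V$ be the set of pairs $(y,v)$ such that the integral curve of $v$ starting at $y$ exists for all real times in $[0,1]$, and let $\exp(y,v)$ be its endpoint. Then $\Omega$ is a $G$--invariant open neighborhood of $Q\times\{0\}$, and $\exp:\Omega\to Q$ is holomorphic and equivariant. Hence $\pi\circ\exp$ descends to a local spray on the vector bundle $E_0=(Q\times V)/G$. Its fiber derivative $[y,v]\mapsto d\pi(v(y))$ is surjective.
\end{proof}

\begin{proposition}\label{scheme}
Let $f:M\to Y$ be as in section~\ref{sec jets}, and assume that the common zero set of the $g_j\circ f$ has codimension $\ge2$ in $M$. Then $\mathrm{Fr}_k(M)$ is a scheme for $k\gg0$.
\end{proposition}

\begin{proof}
The largest open subscheme of $\mathrm{Fr}_k(M)$ is invariant under $G_k$. It is therefore the preimage of an open subspace $M_k\subset M$, and $M_k\subset M_{k+1}$. As $M$ is noetherian, it suffices to show that every closed point $x$ lies in some $M_k$.

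By the assumption on the codimension, any formal coordinates at $x$ become transversal after a general linear change. Fix such coordinates, let $k$ be given by Lemma~\ref{lift}, and let $y\in\mathrm{Fr}_k(M)$ be their $k$--jet. Let $Y_k$ be the affine scheme of points of $Y$ with values in $\C[t_1,t_2]/(t_1,t_2)^{k+1}$. Restricting a frame to the plane $t_3=\dots=t_n=0$ and applying $f$, we get a morphism $\varphi:\mathrm{Fr}_k(M)\to Y_k$. Let
\[\Gamma\subset Y_k\times M\]
be the reduced closure of the image of $(\varphi,p)$. It is irreducible, and the equation $\Phi(0)=f(c)$ holds for its points $(\Phi,c)$.

Let $(\varphi(y),x')$ be a closed point of $\Gamma$. Choose a morphism $(\Phi,c):\Spec R\to\Gamma$ which sends the closed point to $(\varphi(y),x')$ and the generic point into the dense open set $\{g_1(f(c))\ne0\}$. Lemma~\ref{lift} gives $x'=x$. Thus $(\varphi(y),x)$ lies in the open subspace $\Gamma^\circ$ on which $\Gamma\to Y_k$ is quasi--finite. By \ref{spaces}(c), $\Gamma^\circ$ is a scheme.

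The morphism $\mathrm{Fr}_k(M)\to\Gamma$ is affine, because $p$ is affine and $\Gamma\to M$ is separated. The preimage of $\Gamma^\circ$ is hence an open subscheme containing $y$, and $x\in M_k$.
\end{proof}

\begin{remark}
Let $\phi:E_0\to T_X$ be the fiber derivative of the local spray above. The vector field $(y,v)\mapsto(v(y),0)$ descends to a quadratic $\phi$--vector field on $E_0$ in the sense of \cite{KM}, and our local spray is its exponential spray. By the criterion proved there, the symmetrized $\phi$--Atiyah class of $E_0$ in $H^1(X,S^2E_0^*\otimes E_0)$ vanishes, although $E_0$ need not be negative.
\end{remark}

\section{Negative cones}\label{sec cones}

By a \emph{negative cone} over a compact manifold $X$ we mean a reduced closed analytic subspace $Z\subset X\times\C^N$ with the following two properties. The fibers of $Z\to X$ are linear subspaces of $\C^N$, and the second projection $q:Z\to\C^N$ restricts to a closed embedding
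\[Z\setminus(X\times\{0\})\longrightarrow\C^N\setminus\{0\}.\]
The dimension of the fibers is allowed to jump. Negativity of linear spaces was introduced by Grauert (\cite{Gra}), and its relation to the Moishezon property is classical, see for example \cite{Ra}. We need a negative cone through which a surjection of vector bundles factors.

\begin{proposition}\label{cone}
Let $E_0$ be a vector bundle on a compact Moishezon manifold $X$. Then there are a negative cone $Z$, a vector bundle $E$, and fiberwise linear holomorphic maps
\[E\xrightarrow{\ \lambda\ }Z\xrightarrow{\ \ell\ }E_0\]
over $X$ such that $\ell\circ\lambda$ is surjective.
\end{proposition}

\begin{proof}
Let $T\to X$ be \'etale and surjective, with $T$ affine. Let $T'$ be a projective closure of $T$. The closure of the graph in $T'\times X$ is proper over $T'$ and is an isomorphism over $T$. By \cite{RG}, Corollaire~5.7.12, it is dominated by a blow--up $\bar T$ of $T'$ with center outside $T$. We thus have a projective scheme $\bar T\subset\PP^r$ and a morphism $\mu:\bar T\to X$ extending $T\to X$.

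Let $H=\bigoplus H_m$ be the homogeneous coordinate ring of $\PP^r$. The graph of $\mu$ is a closed subspace of $\PP^r\times X$; let $I\subset H\otimes\OO_X$ be its homogeneous ideal. On $X\times X$ consider the graded algebra
\[\mathcal B=(H\otimes\OO_{X\times X})/(\mathrm{pr}_1^*I+\mathrm{pr}_2^*I).\]
Its $\mathrm{Proj}$ is the subspace of $\bar T\times X\times X$ defined by $x_1=\mu(y)=x_2$, which lies schematically over the diagonal $\Delta$. The sheaf associated with the finitely generated graded module $I_\Delta\mathcal B$ is therefore zero. By this and Serre's theorems we can fix $m$ so large that
\begin{enumerate}
\item $I_\Delta\mathcal B_m=0$,
\item $\mu_*\OO(m)=(H_m\otimes\OO_X)/I_m$,
\item $\mu^*E_0\otimes\OO(m)$ is generated by finitely many sections, say by $b$ of them.
\end{enumerate}
Put $S=(\mu_*\OO(m))^{\oplus b}$ and $L=\Spec_X\operatorname{Sym}S$. By 2.), $L$ is a closed subspace of $X\times\A^N$ with linear fibers, where $\A^N$ is the dual of $H_m^{\oplus b}$.

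The projection $L\to\A^N$ is proper. We claim that it is a monomorphism over $\A^N\setminus\{0\}$. A point of $\A^N\setminus\{0\}$ with values in a scheme $B$ is a surjection $a:H_m^{\oplus b}\otimes\OO_B\to\OO_B$. If $(x_1,a)$ and $(x_2,a)$ are points of $L$, then $a$ factors through $(x_1,x_2)^*\mathcal B_m^{\oplus b}$. By 1.) this forces $I_\Delta\OO_B=0$, i.e., $x_1=x_2$. A proper monomorphism is a closed immersion, so $Z=L_{\mathrm{red}}$ is a negative cone.

By 3.) there is an inclusion of vector bundles $\iota:\mu^*E_0^*\to\OO(m)^{\oplus b}$ with locally free cokernel. It induces a map $E_0^*\to S$, hence a map $\ell:Z\to E_0$. Restriction of sections to the open set $T\subset\bar T$ gives
\[(\mu|_T)^*E_0^*\longrightarrow(\mu|_T)^*S\longrightarrow\OO(m)^{\oplus b}|_T,\]
and the composition is $\iota|_T$. As $\mu|_T$ is \'etale and surjective, the dual map $S^*\to E_0$ is a surjection of sheaves.

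By Theorem~\ref{structure} there are a vector bundle $E$ and a surjection $E\to S^*$. The corresponding map $S\to E^*$ defines a morphism $E\to L$, which factors through $\lambda:E\to Z$ because $E$ is reduced. The composition $\ell\circ\lambda$ is the surjection $E\to S^*\to E_0$.
\end{proof}

\section{Oka manifolds}\label{sec oka}

Let $Z$ be a negative cone over $X$, with projection $q=(q_1,\dots,q_N)$. For $r\in\mathbb R_{>0}^N$ put
\[Z(r)=\{z\in Z\mid|q_i(z)|\le r_i\text{ for all }i\}.\]
These sets are compact. They exhaust $Z$, and they form a basis of neighborhoods of the zero section. Two holomorphic maps $f,\tilde f$ from a neighborhood of the zero section to $X$ will be called \emph{tangent} if, for every $z\in Z$, the curves $\tau\mapsto f(\tau z)$ and $\tau\mapsto\tilde f(\tau z)$ have the same value and the same derivative at $\tau=0$.

\begin{theorem}\label{main}
For a compact Moishezon manifold $X$ the following conditions are equivalent:
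\begin{enumerate}
\item $X$ is an Oka manifold,
\item $X$ is subelliptic,
\item $X$ is elliptic.
\end{enumerate}
\end{theorem}

\begin{proof}
In view of \ref{sprays} and \ref{okadef}, we only have to show that 1.) implies 3.). Let $(E_0,s_0)$ be a local dominating spray as in Theorem~\ref{structure}, and let $E\xrightarrow{\lambda}Z\xrightarrow{\ell}E_0$ be given by Proposition~\ref{cone}. The map $f_0=s_0\circ\ell$ is holomorphic near $Z(r^0)$ for some small $r^0$.

Fix a Riemannian metric on $X$. Define $r^1,r^2,\dots$ by doubling one entry at a time, in cyclic order. By Proposition~\ref{extend} below, there are maps $f_\nu$, holomorphic near $Z(r^\nu)$ and tangent to $f_0$, such that $\operatorname{dist}(f_{\nu+1},f_\nu)\le2^{-\nu}$ on $Z(r^\nu)$. The maps $f_\nu\circ\lambda$ converge uniformly on compact sets to a holomorphic map $s:E\to X$. Along the zero section, $s$ has the same values and the same fiber derivative as $s_0\circ\ell\circ\lambda$. Since $\ell\circ\lambda$ is surjective, $s$ is a dominating spray.
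\end{proof}

By \ref{okadef}, and because images of Moishezon manifolds are Moishezon, we obtain

\begin{corollary}
Let $X\to B$ be an unramified covering or a holomorphic fiber bundle with Oka fiber, where $X$ is a compact Moishezon manifold. Then $X$ is elliptic if and only if $B$ is.
\end{corollary}

\begin{remark}
Some condition on the algebraic dimension is needed in Theorem~\ref{main}. By \cite{KM}, the blow--up $X'$ of a point in a torus of algebraic dimension zero is Oka but not elliptic. A factor of an elliptic product is elliptic. The products $X'\times\PP^a$ are therefore nonelliptic compact Oka manifolds, and in dimension $n$ they realize every algebraic dimension $a\le n-2$.
\end{remark}

It remains to prove the extension result. Oka principles for $1$--convex sources are due to Prezelj and Stopar (\cite{Pr}, \cite{Sto}), and the latter is used in \cite{FL}. For a cone there is a short direct argument, which allows singularities. It is Forstneri\v c's method of gluing sprays (\cite{Fo}, 5.9), with the splitting given by a Laurent expansion.

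\begin{proposition}\label{extend}
Let $X$ be a compact Oka manifold with a local dominating spray $(E_0,s_0)$, and let $Z$ be a negative cone over $X$. Let $r'$ arise from $r$ by increasing one entry. Then every map $f$ to $X$ which is holomorphic near $Z(r)$ is a uniform limit on $Z(r)$ of maps which are holomorphic near $Z(r')$ and tangent to $f$.
\end{proposition}

\begin{proof}
We may assume that the first entry is increased. For numbers $1<\theta_1<\theta_2<\theta_3<\theta_4$, define open subsets of $\C^N$ by
\begin{align*}
A_j&=\{\zeta\mid|\zeta_i|<\theta_jr_i\text{ for all }i\},\\
B_j&=\{\zeta\mid|\zeta_1|>r_1/\theta_j,\ |\zeta_i|<\theta_jr_i\text{ for }i\ge2\},\qquad C_j=A_j\cap B_j.
\end{align*}
As $q$ is proper, we can choose $\theta_4$ so close to $1$ that $f$ is holomorphic on $q^{-1}(A_4)$. The space $Z_1=\{q_1\ne0\}\subset Z$ is a closed subspace of $\C^*\times\C^{N-1}$, hence Stein.

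\medskip
\noindent\textbf{Claim~1:} \emph{There are sections $\xi_1,\dots,\xi_p$ of $f^*E_0$ over $q^{-1}(A_4)$ and a number $\delta>0$ with the following property. Put $W_j=\{w\in\C^p\mid|w|<j\delta\}$. Then
\[\sigma(z,w)=s_0\Big(q_1(z)^2\sum\nolimits_iw_i\,\xi_i(z)\Big)\]
is holomorphic near $q^{-1}(\bar A_3)\times\bar W_4$, and $\partial_w\sigma$ is surjective on $q^{-1}(\bar C_3)\times\bar W_4$.}

\medskip
\noindent\emph{Proof of Claim~1.} By Grauert's direct image theorem, $q_*f^*E_0$ is coherent on the polydisc $A_4$. By Cartan's Theorem~A, finitely many sections $\xi_i$ generate it along the compact set $\bar C_3$. Since $q$ is a closed embedding over a neighborhood of $\bar C_3$, the $\xi_i$ generate $f^*E_0$ along $q^{-1}(\bar C_3)$. There $q_1$ has no zeros, and $s_0$ is dominating. So $\partial_w\sigma$ is surjective on $q^{-1}(\bar C_3)\times\{0\}$, and by compactness any small $\delta$ will do.

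\medskip
\noindent\textbf{Claim~2:} \emph{For every $\eta\in(0,\delta)$ there are holomorphic maps $g:Z_1\times\C^p\to X$ and $c:C_1\times W_2\to\C^p$ with $|c|\le\eta$ and}
\begin{equation}\label{transition}
g(z,w)=\sigma\big(z,w+c(q(z),w)\big)\quad\text{\emph{on }}q^{-1}(C_1)\times W_2.
\end{equation}

\noindent\emph{Proof of Claim~2.} The compact set $K=q^{-1}(\bar C_3)\times\bar W_4$ is defined in $Z_1\times\C^p$ by upper bounds on $|q_i|$, $|1/q_1|$ and $|w_i|$. Hence it is holomorphically convex. Composing $\sigma$ with the radial retractions of $Z$ and $\C^p$ onto slight dilates of $q^{-1}(\bar A_3)$ and $\bar W_4$, we get a continuous map $Z\times\C^p\to X$ which agrees with $\sigma$ near $K$. By Theorem~\ref{oka}, there are holomorphic maps $g_\nu:Z_1\times\C^p\to X$ converging to $\sigma$ uniformly on $K$.

Over the Stein space $\Sigma=q^{-1}(C_3)\times W_4$, the kernel of $\partial_w\sigma$ has a holomorphic complement $\mathcal N$ in the trivial bundle $\Sigma\times\C^p$. By the inverse function theorem with parameters,
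\[(z,w,v)\longmapsto\big(z,w,\sigma(z,w+v)\big)\]
maps a neighborhood of the zero section of $\mathcal N$ biholomorphically onto a neighborhood of the graph of $\sigma$ in $\Sigma\times X$. On the relatively compact subset $\Sigma'=q^{-1}(C_2)\times W_3$ we can thus write, for large $\nu$,
\[g_\nu(z,w)=\sigma\big(z,w+c_\nu(z,w)\big),\]
where the $c_\nu$ are holomorphic and tend to zero uniformly.

Now $\Sigma'$ is a closed subspace of the Stein manifold $C_2\times W_3$. By Cartan's Theorem~B, the restriction $\OO(C_2\times W_3)\to\OO(\Sigma')$ is a surjection of Fr\'echet spaces, hence open. So the $c_\nu$ have extensions which tend to zero uniformly on $C_1\times W_2$. Taking $\nu$ large proves Claim~2.

\medskip
\noindent\textbf{Claim~3:} \emph{There is a constant $\kappa$ with the following property. For all small $\eta$ and every $c$ as in Claim~2, there are holomorphic maps $\alpha:A_1\to\C^p$ and $\beta:B_1\to\C^p$, bounded by $\kappa\eta<\delta$, such that $\alpha(\zeta)=\beta(\zeta)+c(\zeta,\beta(\zeta))$ on $C_1$.}

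\medskip
\noindent\emph{Proof of Claim~3.} Expand a bounded holomorphic map $u:C_1\to\C^p$ into a Laurent series in $\zeta_1$. Write $u=u^++u^-$, where $u^-$ collects the negative powers. Then $u^+$ is holomorphic on $A_1$ and $u^-$ is holomorphic on $B_1$. Cauchy's formula bounds $u^+$ where $|\zeta_1|\le r_1$ and $u^-$ where $|\zeta_1|\ge r_1$, and the identity $u=u^++u^-$ gives bounds on the remaining parts. Hence
\[\sup\nolimits_{A_1}|u^+|\le\kappa\sup|u|,\qquad\sup\nolimits_{B_1}|u^-|\le\kappa\sup|u|,\]
with $\kappa$ independent of $u$.

Let $\kappa\eta<\delta$. The operator $u\mapsto c(\,\cdot\,,-u^-)$ maps the ball $\{\sup|u|\le\eta\}$ to itself. By Cauchy's estimate for $\partial_wc$ on $C_1\times W_1$, its Lipschitz constant is at most $p\kappa\eta/\delta$. For small $\eta$ it has a fixed point $u$. The maps $\alpha=u^+$ and $\beta=-u^-$ prove Claim~3.

\medskip
Define
\[\tilde f(z)=\begin{cases}\sigma\big(z,\alpha(q(z))\big)&\text{on }q^{-1}(A_1),\\[2pt] g\big(z,\beta(q(z))\big)&\text{on }q^{-1}(B_1).\end{cases}\]
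By \eqref{transition} and Claim~3, the two expressions agree on $q^{-1}(C_1)$. So $\tilde f$ is holomorphic on $q^{-1}(A_1\cup B_1)$, which contains $Z(r')$. We have $\sigma(z,0)=f(z)$, hence $\tilde f$ tends to $f$ uniformly on $Z(r)$ as $\eta\to0$. Finally, $q_1(\tau z)^2=\tau^2q_1(z)^2$, and so $\tilde f$ is tangent to $f$ by the definition of $\sigma$. This completes the proofs of Proposition~\ref{extend} and Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{KKLV}
\bibitem[Ar]{Ar} M. Artin, Algebraization of formal moduli II, Ann. of Math. 91 (1970), 88--135.
\bibitem[AKZ]{AKZ} I. Arzhantsev, S. Kaliman, M. Zaidenberg, Varieties covered by affine spaces, uniformly rational varieties and their cones, Adv. Math. 437 (2024).
\bibitem[BB]{BB} F. Bogomolov, C. B\"ohning, On uniformly rational varieties, Amer. Math. Soc. Transl. Ser. 2, 234 (2014), 33--48.
\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non--Archimedean analysis}, Springer, 1984.
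\bibitem[El]{El} R. Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, Ann. Sci. \'Ecole Norm. Sup. 6 (1973), 553--603.
\bibitem[Fo]{Fo} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.
\bibitem[FL]{FL} F. Forstneri\v c, F. L\'arusson, Every projective Oka manifold is elliptic, Math. Res. Lett. (2026).
\bibitem[Gra]{Gra} H. Grauert, \"Uber Modifikationen und exzeptionelle analytische Mengen, Math. Ann. 146 (1962), 331--368.
\bibitem[Gr]{Gr} M. Gromov, Oka's principle for holomorphic sections of elliptic bundles, J. Amer. Math. Soc. 2 (1989), 851--897.
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem[KKLV]{KKLV} F. Knop, H. Kraft, D. Luna, Th. Vust, Local properties of algebraic group actions, DMV Seminar 13, Birkh\"auser, 1989, 63--75.
\bibitem[Kn]{Kn} D. Knutson, \emph{Algebraic spaces}, Lecture Notes in Math. 203, Springer, 1971.
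\bibitem[Ku]{Ku} Y. Kusakabe, Oka complements of countable sets and nonelliptic Oka manifolds, Proc. Amer. Math. Soc. 148 (2020), 1233--1238.
\bibitem[KM]{KM} Y. Kusakabe, S. Matsumura, Atiyah classes and ellipticity of Oka manifolds, arXiv:2610.12175.
\bibitem[Pr]{Pr} J. Prezelj, A relative Oka--Grauert principle for holomorphic submersions over $1$--convex spaces, Trans. Amer. Math. Soc. 362 (2010), 4213--4228.
\bibitem[Ra]{Ra} J. H. Rabinowitz, Moi\v sezon spaces and positive coherent sheaves, Proc. Amer. Math. Soc. 71 (1978), 237--240.
\bibitem[RG]{RG} M. Raynaud, L. Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971), 1--89.
\bibitem[Sch]{Sch} H.-W. Schuster, Locally free resolutions of coherent sheaves on surfaces, J. Reine Angew. Math. 337 (1982), 159--165.
\bibitem[St]{St} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[Sto]{Sto} K. Stopar, Approximation of holomorphic mappings on $1$--convex domains, Internat. J. Math. 24 (2013).
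\bibitem[Th]{Th} R. W. Thomason, Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes, Adv. Math. 65 (1987), 16--34.
\bibitem[To]{To} B. Totaro, The resolution property for schemes and stacks, J. Reine Angew. Math. 577 (2004), 1--22.
\bibitem[Vo]{Vo} C. Voisin, A counterexample to the Hodge conjecture extended to K\"ahler varieties, Int. Math. Res. Not. 2002, no. 20, 1057--1075.
\end{thebibliography}

\end{document}
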